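# Liouville Correspondence Beyond the Ehrenfest Time: Weak Localization on Hyperbolic Surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that on every closed oriented hyperbolic surface the energy averaged quantum Liouville spectral projectors approach their classical counterparts, with a power-saving error, at a frequency resolution corresponding to any time $\kappa\log(1/h)$ with $\kappa<3$. We then compute the first quantum interference correction. It has order $h$, appears at time $2\log(1/h)$, and is a sum over those square roots of periodic orbits that lie in the commensurator of the surface group. On every nonarithmetic surface this sum tends to a plateau. For a generic surface the plateau is exactly the weak localization term predicted by random matrix theory. No disorder average or diagonal approximation is used.

## I. INTRODUCTION

A bound quantum system has a discrete spectrum, so it cannot imitate chaotic classical motion forever. A quantitative correspondence principle should say how long the imitation lasts and how it first fails.

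Wilkie and Brumer [1] posed the correspondence problem in the Liouville picture. They argued that for chaotic systems the projectors onto the Liouville eigenstates $|n,m)=|n\rangle\langle m|$ tend to the classical spectral projectors of the same energy and frequency,

$$|n,m)(n,m|\;\to\; dE\,d\lambda\;\Upsilon_{E,\lambda}. \tag{1}$$

Their derivation is formal and has no error estimate. The left side has rank one and the right side has infinite rank, so Eq. (1) must be read as a statement about averages over $n$ and $m$. In that form it is the sum rule of Feingold and Peres [2], proved at fixed frequency resolution by Zelditch and by Combescure and Robert [3]. To reach resolution $1/T$ one must control time correlation functions up to time $T$.

On a surface of curvature $-1$ the relevant scale is the Ehrenfest time, which we normalize as $T_E=\log(1/h)$. The long-time Egorov theorem [4] describes an evolved observable up to $T_E/2$, and hence a two-time correlation up to $T_E$. Such estimates underlie the logarithmic rates of quantum ergodicity [5]. The anisotropic calculus of Dyatlov, Zahl and Jin [6] describes one observable up to $T_E$, so even when applied to both observables it stops short of $2T_E$. Anantharaman and Zelditch [7] intertwine the two evolutions exactly by modifying the quantization. Han [8] reaches all logarithmic forward times for diagonal matrix elements in Zelditch's quantization. Neither work evaluates the correlation function considered here.

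At and beyond $2T_E$, semiclassical theory predicts an interference effect, weak localization or coherent backscattering [9]. It is attributed to pairs of paths that traverse a loop in opposite senses, and its derivation assumes that all other pairs cancel. Related random matrix predictions have been proved for random surfaces and randomly perturbed Hamiltonians [10]. We know of no proof of weak localization for a fixed bound system.

We work on an arbitrary closed oriented hyperbolic surface of area $V$. Let $\hat A,\hat B$ be observables whose classical limits $A,B$ have zero mean, and let $w$ be an energy weight of width $\epsilon$. With the conventions of Sec. II, the quantum and classical correlation functions are

$$C_h(t)=\frac{2\pi h^2}{V}\sum_{n,m}w(E_n)A_{nm}B_{mn}e^{i\lambda_{nm}t},\qquad C(t)=\langle A_tB\rangle . \tag{2}$$

We prove three statements. First, for all $t$,

$$|C_h(t)-C(t)|\le K\left(he^{-c|t|}+h^2+\frac{h^3e^{|t|}}{\epsilon}\right). \tag{3}$$

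For fixed $w$, correspondence therefore lasts until $3T_E$.

Second, for fixed $w$ the limit

$$Q(\tau)=\lim_{h\to0}\frac{C_h(2T_E+\tau)-C(2T_E+\tau)}{h} \tag{4}$$

exists locally uniformly in $\tau$. It is given by the periodic orbit sum (23).

Third, if the surface is not arithmetic, then

$$\lim_{\tau\to\infty}hQ(\tau)=\frac1{T_H}\int_{-\infty}^{\infty}\langle(\Theta A)_t\,\check B\rangle\,dt . \tag{5}$$

Here $T_H$ is the Heisenberg time, $\check B$ is the time reverse of $B$, and $\Theta$ is a finite sum of symmetry operators, given in Eq. (29). For almost every surface of genus at least three, $\Theta=1$.

The method is a Selberg trace formula with two observables inserted. Formulas with one inserted observable are due to Zelditch and Biró [11]. The cancellation assumed in the physics literature is supplied by the theorems of Ratner [12] and Shah [13].

Section II fixes the setting. Section III proves Eq. (3) and deduces correspondence for the projectors. Section IV proves Eqs. (4) and (5). Section V gives applications to matrix elements, and Sec. VI is a summary. Three technical steps are placed in appendices.

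## II. LIOUVILLE DYNAMICS ON A HYPERBOLIC SURFACE

Let $M=\Gamma\backslash\mathbb H$, where $\Gamma$ is a torsion-free cocompact lattice in $G=PSL_2(\mathbb R)$. Write the Laplace eigenvalues as $\frac14+r_n^2$ with $r_n\ge0$, and set $r_n=0$ for the finitely many eigenvalues below $\frac14$. Define $P|n\rangle=r_n|n\rangle$ and $\hat H=hP$, where $h$ denotes the reduced Planck constant. Then $E_n=hr_n$, and the Liouville frequencies are $\lambda_{nm}=r_n-r_m$. The classical motion is the unit speed geodesic flow on every energy shell.

The observables $\hat A,\hat B$ are classical pseudodifferential operators of order zero, independent of $h$. Smooth functions of position are examples. The principal symbols $A,B$ are smooth functions on the unit tangent bundle $\Sigma=\Gamma\backslash G$, and $\langle\cdot\rangle$ is the microcanonical average over $\Sigma$. We assume $\langle A\rangle=\langle B\rangle=0$. This is arranged by subtracting constants, which changes no off-diagonal matrix element.

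With the product $(X|Y)=\mathrm{Tr}\,X^\dagger Y$ we have

$$A_{nm}B_{mn}=(\hat B^\dagger|n,m)(n,m|\hat A).$$

Thus $C_h$ is the Fourier transform of the energy averaged Liouville projectors.

The weight $w$ is real, smooth, and supported in a fixed compact interval $I\subset(0,\infty)$. We require

$$\int w(E)E\,dE=1,\qquad \int|w^{(k)}|\,dE\le K_k\epsilon^{-k}\quad(k\ge0),\qquad h^\mu\le\epsilon\le1, \tag{6}$$

for some fixed $\mu<1$. The Heisenberg time at energy $E$ is $VE/h$. We define $1/T_H=(h/V)\int w\,dE$, the average of its inverse with weight $w(E)E$. Constants $K$ never depend on $h$, $\epsilon$, the time or the periodic orbit. The constant $c>0$ depends only on $M$.

The geodesic flow and the unstable horocycle flow are right multiplication by the first two of the matrices

$$\mathsf a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\quad \mathsf n_b=\begin{pmatrix}1&0\\b&1\end{pmatrix},\quad \mathsf k_\eta=\frac1{\sqrt2}\begin{pmatrix}1&\eta\\-\eta&1\end{pmatrix}. \tag{7}$$

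The third, with $\eta=\pm1$, turns a tangent vector through a right angle. We write $F_t(\xi)=F(\xi\mathsf a_t)$, and $\check F$ for $F$ evaluated at the reversed velocity. The self-adjoint operator $U$ on $L^2(\Sigma)$ is defined by $e^{ibU}F(\xi)=F(\xi\mathsf n_b)$. Since $\mathsf n_b\mathsf a_t=\mathsf a_t\mathsf n_{be^t}$, every bounded function $f$ satisfies

$$f(U)F_t=\big(f(e^tU)F\big)_t . \tag{8}$$

Both flows mix at known rates [14]. If $F,F'$ are smooth and one of them has zero mean, then

$$|\langle F_tF'\rangle|\le Ke^{-c|t|},\qquad |\langle(e^{ibU}F)F'\rangle|\le K(1+|b|)^{-c}. \tag{9}$$

The matrix elements of the nonstationary classical projector are therefore smooth in $\lambda$. They do not depend on $E$, and we write

$$\Upsilon_\lambda(A,B)=\frac1{2\pi}\int e^{-i\lambda t}\langle A_tB\rangle\,dt,\qquad S(A,B)=2\pi\Upsilon_0(A,B). \tag{10}$$

## III. CORRESPONDENCE

### A. A Trace Formula for Two Observables

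We begin by reducing Eq. (3) to a smoothed estimate. Complex conjugation commutes with $P$ and reverses time, so we may take $t\ge0$.

For $t\le10$, Egorov's theorem and the local Weyl law give $C_h-C=O(h)$. The law is used in the form [15]

$$\mathrm{Tr}[\psi(R-P)\hat Z]=\frac{VR}{2\pi}\langle Z\rangle+O(1),$$

where $\hat Z$ has order zero and the Fourier transform of $\psi$ has small support and equals one near the origin. By Eq. (6), convolution with $\psi$ changes $w(h\,\cdot)$ only negligibly. The Weyl bound also shows that $C_h$ is uniformly bounded, so Eq. (3) is trivial for $t\ge3T_E$.

Now let $10\le t_0\le3T_E$, and let $g$ be supported in $(t_0-1,t_0+1)$. We shall prove

$$\left|\int g\,(C_h-C)\,dt\right|\le K\|g\|_{C^{k_0}}\left(he^{-ct_0}+h^2+\frac{h^3e^{t_0}}{\epsilon}\right), \tag{11}$$

where the integer $k_0$ does not depend on the observables.

This implies Eq. (3). Write $\delta(t-t_0)=g_a^{(k_0+2)}+g_b$, where $g_a$ is $(t-t_0)_+^{k_0+1}/(k_0+1)!$ times a smooth cutoff and $g_b$ is smooth. Differentiating $C_h-C$ in time replaces $\hat A$ by $i[P,\hat A]$, which again has order zero and a symbol of zero mean. We may therefore move the derivatives onto $C_h-C$ and apply Eq. (11) to $g_a$ and $g_b$.

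To state the trace formula, take $x,y\in\mathbb H$ at distance $d$. Let $\xi_i$ and $\xi_f$ be the initial and final velocities of the geodesic from $y$ to $x$. Let $g_1$ be a real cutoff of fixed shape, equal to one for $|t-t_0|\le2$ and zero for $|t-t_0|\ge3$. Appendix A shows that

$$\int g\,C_h\,dt=\sum_{\{\gamma\}}I_\gamma+O(h^2), \tag{12}$$

$$I_\gamma=\frac1{2\pi V}\int dE\,Ew(E)\int_{\Gamma_\gamma\backslash(\mathbb H\times\mathbb H)}\frac{e^{iE(d_+-d_-)/h}}{\sqrt{\sinh d_+\sinh d_-}}\;\alpha(x,y)\,\beta(x,\gamma y)\,dx\,dy . \tag{13}$$

The sum runs over the conjugacy classes of $\Gamma$, and $\Gamma_\gamma$ is the centralizer of $\gamma$. The two path lengths are $d_+=d(x,y)$ and $d_-=d(x,\gamma y)$. The amplitudes are finite sums

$$\alpha=A(\xi_f)g(d)+\sum_{j\ge1}(h/E)^j\alpha_j,\qquad \beta=B(\xi_i)g_1(d)+\sum_{j\ge1}(h/E)^j\beta_j . \tag{14}$$

Each $\alpha_j$ is a finite sum of terms $F(\xi_f)\coth^k\!d\;g^{(m)}(d)$ with $F\in C^\infty(\Sigma)$ independent of $t_0$. Each $\beta_j$ has the same form in $\xi_i$ and $g_1$.

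In particular, $\alpha$ and $\beta$ have bounded covariant derivatives in $x$ and $y$, uniformly in $t_0$. The supports of all the integrands together have volume $O(e^{2t_0})=O(h^{-6})$.

### B. Correspondence for Correlation Functions

For $\gamma=1$ the phase in Eq. (13) vanishes. In polar coordinates about $y$, the area element cancels the factor $1/\sinh d$, and $\xi_f=\xi_i\mathsf a_d$. The leading amplitudes then give $\int gC\,dt$. Every term of order $h$ is a classical correlation with $A$ or $B$ as one factor. By Eq. (9),

$$I_1=\int gC\,dt+O(he^{-ct_0}+h^2). \tag{15}$$

Next let $\gamma\ne1$ translate its axis by $2l$, and let $\ell_0$ be the length of the underlying primitive periodic orbit. We have $l\ge l_*$, where $2l_*$ is the length of the shortest periodic orbit.

Let $z(s,u)$ be the point at signed distance $u$ from the point $s$ of the axis. The area element is $\cosh u\,ds\,du$, and $\gamma z(s,u)=z(s+2l,u)$. Put

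$$y=z(s,u),\qquad x=z(s+l+\sigma,u'),\qquad s\in\mathbb R/\ell_0\mathbb Z .$$

With $\theta=\tanh u\tanh u'$, the distance formula reads

$$\cosh d_\pm=\cosh u\cosh u'\,[\cosh(l\pm\sigma)-\theta]. \tag{16}$$

Let $\phi=d_+-d_-$. Dividing the difference of the two equations (16) by their sum gives

$$\tanh\frac{d_++d_-}2\,\tanh\frac\phi2=\frac{\sinh l\sinh\sigma}{\cosh l\cosh\sigma-\theta}.$$

Hence $|\phi|\ge\tanh l_*\tanh|\sigma|$.

The energy integral in Eq. (13) decays faster than any power of $\epsilon|\phi|/h$, and the total volume is $O(h^{-6})$. We may therefore insert a cutoff $\zeta(\sigma)$, equal to one near zero and supported in $|\sigma|\le l_*/2$. The resulting error, summed over all classes, is $O(h^\infty)$. Up to this error,

$$I_\gamma=\frac1{2\pi V}\iint Y_\gamma\,du\,du',\qquad Y_\gamma=\int_0^{\ell_0}\!ds\int d\sigma\,\zeta(\sigma)\int dE\,Ew(E)\,e^{iE\phi/h}J\alpha\beta, \tag{17}$$

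where $J=\cosh u\cosh u'/\sqrt{\sinh d_+\sinh d_-}$.

On the support of $\zeta$ we have $d_\pm\ge l_*/2$, and the bracket in Eq. (16) is comparable to $e^l$. Logarithmic differentiation of Eq. (16) then gives the following facts, uniformly in $\gamma,u,u'$:

- $\partial_\sigma\phi$ is bounded above and below by positive constants, and its $\sigma$ derivatives are bounded.
- $J$ and its $\sigma$ derivatives are $O(e^{-l})$.
- $d_\pm=|u|+|u'|+l+O(1)$.

As $\sigma$ varies, $x$ moves at speed $\cosh u'$ along a curve of constant curvature less than one. Thus $\partial_\sigma^k(\alpha\beta)=O(e^{k|u'|})$, and each integration by parts in $\sigma$ gains a factor $he^{|u'|}$.

Since the integrand is periodic in $s$, we may instead first replace $s$ by $s-\sigma$. Then $x$ is at rest while $y$ and $\gamma y$ move at speed $\cosh u$, and each integration by parts gains $he^{|u|}$.

We integrate by parts either four times or not at all, choosing the better of the two parametrizations. Two further integrations by parts in $E$ give a factor $(1+\epsilon|\sigma|/h)^{-2}$. It follows that

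$$|Y_\gamma|\le K\,\frac h\epsilon\,\ell_0e^{-l}\,\min\big(1,\,he^{|u|},\,he^{|u'|}\big)^4, \tag{18}$$

and that $Y_\gamma=0$ unless $|u|+|u'|+l=t_0+O(1)$. The two paths therefore interfere only when both endpoints lie at distance about $T_E$ or more from the axis. This is the origin of the delay $2T_E$.

Put $\tau_0=t_0-2T_E$. The smaller of $|u|,|u'|$ is at most $T_E+(\tau_0-l)/2+O(1)$, and it determines the larger to within $O(1)$. Integration of Eq. (18) gives

$$|I_\gamma|\le K\frac h\epsilon\,\ell_0e^{-l}\,\Psi(\tau_0-l),\qquad \Psi(X)=\begin{cases}1+X,&X\ge0,\\ e^{2X},&X<0.\end{cases} \tag{19}$$

By the prime geodesic theorem [16], the sum of $\ell_0$ over classes with $2l\le X$ is $O(e^X)$. Grouping the classes by the integer part $j$ of $l$, we find

$$\sum_{\{\gamma\}\ne1}|I_\gamma|\le K\frac h\epsilon\sum_{j\ge0}e^j\,\Psi(\tau_0-j)\le K\frac h\epsilon e^{\tau_0}=K\frac{h^3e^{t_0}}\epsilon . \tag{20}$$

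Equations (12), (15) and (20) prove Eq. (11), and hence Eq. (3).

### C. Correspondence for Spectral Projection Operators

Let $0\le\vartheta\le1$ be supported in $[-1,1]$ and equal to one on $[-\frac12,\frac12]$. Define the broadened delta function $\delta_T(\lambda)=(2\pi)^{-1}\int\vartheta(t/T)e^{i\lambda t}dt$. Integrating Eq. (3) and using Eq. (9), we obtain, uniformly in $\lambda$,

$$\frac{2\pi h^2}V\sum_{n,m}w(E_n)\,\delta_T(\lambda_{nm}-\lambda)\,(\hat B^\dagger|n,m)(n,m|\hat A)=\Upsilon_\lambda(A,B)+O\!\left(e^{-cT/2}+h+\frac{h^3e^T}\epsilon\right). \tag{21}$$

This is a quantitative form of Eq. (1). For $\epsilon=h^\mu$ with $0\le\mu<1$, and $T=\kappa T_E$, the error is a positive power of $h$ whenever $0<\kappa<3-\mu$.

## IV. PERIODIC ORBIT CORRECTIONS

The scar terms retained in Ref. [1] oscillate with the action of an orbit and disappear under a smooth energy average. The terms $I_\gamma$ survive that average, because their two paths have equal length. We now evaluate them. From here on $w$ is fixed, and we put $W(E)=|E|w(|E|)$.

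Each $\gamma\ne1$ has two square roots $\rho$ in the full isometry group of $\mathbb H$, a translation and a glide reflection:

$$\rho\,z(s,u)=z(s+l,\delta u),\qquad\delta=\pm1 .$$

The commensurator $\Lambda$ is the group of isometries $\rho$ for which $\Gamma\cap\rho^{-1}\Gamma\rho$ has finite index in $\Gamma$. For $\rho\in\Lambda$, let $T_\rho A$ be the average of the functions $A\circ\rho\circ\gamma'$ over the finitely many cosets $\gamma'\in(\Gamma\cap\rho^{-1}\Gamma\rho)\backslash\Gamma$. This is a smooth function of zero mean on $\Sigma$. It depends only on $\Gamma\rho\Gamma$, and it equals $A$ when $\rho\in\Gamma$.

Define the purely classical profile

$$\mathcal E(\tau;F,F')=\int_{-\infty}^\infty dp\,\Big\langle\big[W(e^{\tau/2}U)F_{p/2}\big]\,F'_{-p/2}\Big\rangle . \tag{22}$$

We shall prove that the limit (4) is

$$Q(\tau)=\frac1V\sum_{\{\rho\}}\frac{\ell_0}{4\sinh l}\;\mathcal E(\tau-\tau_\rho;\,T_\rho A,\check B),\qquad \tau_\rho=\log\big[8(\cosh l+\delta)\big]. \tag{23}$$

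The sum runs over the $\Gamma$-conjugacy classes of elements $\rho\in\Lambda$ with $\rho^2\in\Gamma\setminus\{1\}$.

We first check convergence. Let $\omega_F(q)=\|\mathbf 1_I(e^q|U|)F\|_{L^2}$. By Eq. (8), the integrand of Eq. (22) is at most

$$K\,\omega_F\!\left(\tfrac{\tau+p}2\right)\omega_{F'}\!\left(\tfrac{\tau-p}2\right).$$

We have $\omega_F(q)\le Ke^{4q}\|U^4F\|$, and the norms $\|T_\rho A\|$ and $\|U^4T_\rho A\|$ are bounded uniformly in $\rho$. Hence $|\mathcal E(\tau;T_\rho A,\check B)|\le Ke^{2\tau}$ for $\tau\le0$. By the count used in Eq. (20), the series (23) converges locally uniformly to a continuous function.

When $F$ has zero mean, the second bound in Eq. (9), integrated against a Fejér kernel, shows that $\omega_F(q)$ also decays exponentially as $q\to+\infty$. Each profile in Eq. (23) therefore decays exponentially in both directions. Since $\int W(e^{\tau/2}E)\,d\tau=2\int w\,dE$ for $E\ne0$, we also have

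$$\int\mathcal E(\tau;F,F')\,d\tau=2\,S(F,F')\int w\,dE . \tag{24}$$

### A. The Contribution of One Orbit

Take $g(2T_E+\tau)=\tilde g(\tau)$ with $\tilde g$ smooth and fixed. In Eq. (17) substitute

$$u=\eta(T_E+v),\qquad u'=\delta\eta(T_E+v'),\qquad\sigma=2\eta hb,$$

and sum over $\eta,\delta=\pm1$.

By Eqs. (18)–(20), $Y_\gamma/h$ has an $h$-independent majorant that is integrable in $(v,v')$ and summable over $\gamma$. For fixed $\gamma,v,v'$, the energy integral is $O((1+|b|)^{-2})$. By dominated convergence, we may let $h\to0$ with $\gamma,v,v',b$ fixed. In this limit $\theta\to\delta$, and Eq. (16) gives

$$d_\pm-2T_E\to\tau:=v+v'+\log\frac{\cosh l-\delta}2,\qquad J\to\frac1{\cosh l-\delta},\qquad\frac\phi h\to\eta\varkappa b, \tag{25}$$

where $\varkappa=4\sinh l/(\cosh l-\delta)$.

It remains to find the limit of the amplitudes. Consider the triangle formed by $x$, $y$ and the foot of $x$ on the axis. One side has length $2T_E+O(1)$ and the other two have length $T_E+O(1)$. By the law of cosines, its angle at $x$ is $O(h)$. So $\xi_f(x,y)$ is, up to $O(h)$, the outward normal to the axis continued to $x$. In the same way, $\xi_i(x,\gamma y)$ is the inward normal at $\gamma y$, which is $\Gamma$-equivalent to the inward normal at $y$.

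Write $\gamma=\xi_0\mathsf a_{2l}\xi_0^{-1}$ and $\xi(s)=\xi_0\mathsf a_s\mathsf k_\eta\mathsf a_{T_E}$, orienting $u$ so that $\mathsf k_+$ points to the side $u>0$. The outward normal at $y$ is $\xi(s)\mathsf a_v$. The outward normal at $x$ is the image of $\xi(s+\sigma)\mathsf a_{v'}$ under the square root $\rho$ of sign $\delta$. Moreover,

$$\xi(s)^{-1}\xi(s+\sigma)=\begin{pmatrix}\cosh\frac\sigma2&\eta h\sinh\frac\sigma2\\ \eta h^{-1}\sinh\frac\sigma2&\cosh\frac\sigma2\end{pmatrix}\to\mathsf n_b .$$

Therefore, uniformly in $s$,

$$\alpha\beta=\tilde g(\tau)\,(A\circ\rho)\big(\xi(s)\mathsf n_b\mathsf a_{v'}\big)\,\check B\big(\xi(s)\mathsf a_v\big)+o(1). \tag{26}$$

Regarded as functions of $\xi(s)$, the last factor is invariant under $\Gamma$, and the preceding one is invariant under the lattice $\Gamma'=\rho^{-1}\Gamma\rho\subset G$. Appendix B shows that the average over $s$ of such a product has a limit as $T_E\to\infty$. There are two cases.

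If $\rho\notin\Lambda$, the limit is the product of the two means, which is zero.

If $\rho\in\Lambda$, the limit is the mean of the product over $(\Gamma\cap\Gamma')\backslash G$. Averaging over cosets turns this into

$$\big\langle\big[e^{ibU}(T_\rho A)_{v'}\big]\check B_v\big\rangle .$$

In the second case, the sum over $\eta$ extends the energy integral to the whole line. Fourier inversion gives

$$\sum_\eta2\int db\int_0^\infty dE\,W(E)\,e^{i\eta\varkappa Eb}\,e^{ibU}=\frac{4\pi}\varkappa\,W(U/\varkappa).$$

Collecting the factors in Eqs. (17) and (25), we obtain

$$\lim_{h\to0}\frac{I_\gamma}h=\sum_{\rho\in\Lambda,\ \rho^2=\gamma}\frac{\ell_0}{2V\sinh l}\iint\tilde g(\tau)\,\big\langle\big[W(U/\varkappa)(T_\rho A)_{v'}\big]\check B_v\big\rangle\,dv\,dv'. \tag{27}$$

Change variables to $\tau$ and $p=v'-v$, so that $dv\,dv'=\frac12d\tau\,dp$. By Eq. (8) and the invariance of the mean, the common time shift $(v+v')/2$ can be removed at the cost of multiplying $U$ by $e^{(v+v')/2}$. Since

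$$e^{(v+v')/2}/\varkappa=e^{(\tau-\tau_\rho)/2},$$

the sum of Eq. (27) over all classes is $\int\tilde gQ\,d\tau$, with $Q$ given by Eq. (23).

The errors in Eqs. (12) and (15) are $o(h)$ here. Thus Eq. (4) holds in the sense of distributions. By Eq. (3), applied to $\hat A$ and to $i[P,\hat A]$, the quotients in Eq. (4) and their $\tau$ derivatives are locally bounded. The Arzelà–Ascoli theorem makes the convergence locally uniform. This proves Eqs. (4) and (23).

The result also has a frequency form. Let $t_h\to\infty$ with $t_h\le T_E$. Then Eqs. (3) and (4) give, for each fixed $\tau_1$,

$$\int_{t_h}^{2T_E+\tau_1}e^{-i\lambda t}(C_h-C)\,dt=h^{1+2i\lambda}\int_{-\infty}^{\tau_1}e^{-i\lambda\tau}Q(\tau)\,d\tau+o(h). \tag{28}$$

Unlike the scar terms of Ref. [1], this correction to the nonstationary projectors requires no resonance between $\lambda$ and the frequency of an orbit.

### B. The Plateau

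Suppose that $\Gamma$ is not arithmetic. By Margulis' criterion [17], $\Gamma$ then has finite index in $\Lambda$. Let $N\subset\Gamma$ be a normal subgroup of $\Lambda$ of finite index, and define

$$\Theta=\frac1{[\Gamma:N]}\sum_{\rho_0\in\Lambda/N,\ \rho_0^2\in\Gamma}T_{\rho_0}. \tag{29}$$

The elements $\rho$ in Eq. (23) are exactly the elements with $l>0$ in these cosets $N\rho_0$.

The $\Gamma$-class of $\rho$ splits into $[\Gamma:N\Gamma_\rho]$ classes under $N$, where $\Gamma_\rho$ is the centralizer. For each of them, the primitive length with respect to $N$ is $\ell_N=[N\Gamma_\rho:N]\,\ell_0$. These lengths add up to $[\Gamma:N]\,\ell_0$. Consequently

$$Q(\tau)=\frac1{V[\Gamma:N]}\sum_{\rho_0}\ \sum_{\{\rho\}_N\subset N\rho_0,\ l>0}\frac{\ell_N}{4\sinh l}\;\mathcal E(\tau-\tau_\rho;T_{\rho_0}A,\check B). \tag{30}$$

Appendix C shows that for each coset and each $\psi\in C_c^\infty(\mathbb R)$,

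$$\lim_{X\to\infty}\sum_{\{\rho\}_N\subset N\rho_0}\ell_N\,e^{-l}\,\psi(l-X)=\int\psi\,dt . \tag{31}$$

We have $\tau_\rho=l+\log4+o(1)$ and $4\sinh l\sim2e^l$. The weighted points $\tau_\rho$ in Eq. (30) therefore become uniformly distributed with density $\frac12$, and their weight in a unit interval is bounded.

Each profile is continuous and decays exponentially. The inner sum in Eq. (30) thus tends to $\frac12\int\mathcal E\,d\tau$. By Eq. (24),

$$\lim_{\tau\to\infty}Q(\tau)=\frac{\int w\,dE}{V}\;S(\Theta A,\check B),$$

which is Eq. (5).

Almost every surface of genus at least three is nonarithmetic, has a maximal Fuchsian group [18], and has no orientation-reversing isometry. For such a surface $\Lambda=\Gamma$ and $\Theta=1$. Only the squares $\gamma=\rho^2$ with $\rho\in\Gamma$ then contribute. Their two paths go out along a common stem, circle the orbit $\rho$ in opposite senses, and return along the stem. These are the pairs selected in the semiclassical theory [9]. We have shown that all other pairs together contribute $o(h)$ at fixed $\tau$.

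## V. APPLICATIONS TO MATRIX ELEMENTS

**Diagonal elements.** Take $\hat B=\hat A$ Hermitian and $w\ge0$. Positivity of the Fejér kernel gives

$$\frac{2\pi h^2}V\sum_nw(E_n)|A_{nn}|^2\le\frac1T\int_{-T}^T\Big(1-\frac{|t|}T\Big)C_h(t)\,dt .$$

Apply Eq. (3) with $T=\kappa T_E$, let $h\to0$, and then let $\kappa\to3$. The result is

$$\limsup_{h\to0}\ \log(1/h)\,\frac{2\pi h^2}V\sum_nw(E_n)|A_{nn}|^2\le\frac{S(A,A)}3 . \tag{32}$$

This is the logarithmic rate of Ref. [5], with a constant three times smaller than the one that follows from Ref. [4].

**Comparison with random matrix theory.** This paragraph describes a heuristic prediction and is not used in any proof. Near zero frequency, Eq. (1) assigns the variance $S(A,A)/T_H$ to an off-diagonal element. For an observable even under time reversal, the orthogonal ensemble assigns twice this variance to a diagonal element [19]. Level repulsion removes one level from the neighborhood of $E_n$. The predicted net correction for $t\ll T_H$ is therefore $(2-1)S(A,A)/T_H$. For an odd observable the diagonal elements vanish, and the prediction is $-S(A,A)/T_H$. Equation (5) with $\Theta=1$ gives both values, since $\check A=\pm A$.

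**Sharpness of the order $h$.** The quantity $S(A,A)$ is positive unless $A$ is a time derivative along the flow. No nonzero function of position is such a derivative [20]. On a generic surface, the bound $O(h)$ that Eq. (3) gives for $t=2T_E+O(1)$ therefore cannot be improved.

**Symmetries.** Suppose that $M$ is nonarithmetic and $\Gamma$ is normal in $\Lambda$. Then $\Lambda/\Gamma$ is the isometry group of $M$, and $\Theta A=\sum_{\rho^2=1}A\circ\rho$. For an invariant observable, the plateau is multiplied by the number of solutions of $\rho^2=1$ in this group.

By the Frobenius–Schur formula, this number is $\sum_\pi\nu_\pi\dim\pi$, summed over irreducible representations. Here $\nu_\pi=1,0,-1$ for real, complex and quaternionic $\pi$. This matches the assignment of the three Dyson ensembles to symmetry sectors proposed in Ref. [21].

**Aharonov–Bohm flux.** Let the wave functions obey $\psi(\gamma x)=\chi(\gamma)\psi(x)$ for a unitary character $\chi$. The classical motion is unchanged. In Appendix A the only change is a factor $\bar\chi(\gamma)$ multiplying $I_\gamma$. Thus Eq. (3) still holds, and each term of Eq. (23) acquires the factor $\bar\chi(\rho^2)$.

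If $\Lambda=\Gamma$, the plateau is unchanged when $\chi^2=1$. By the last remark of Appendix C, it vanishes for every other $\chi$. Its value therefore cannot be inferred from the classical flow alone.

**Arithmetic surfaces.** If $\mathrm{tr}\,\gamma>2$, then $(\gamma\pm1)^2=(\mathrm{tr}\,\gamma\pm2)\gamma$, so the matrices $\gamma\pm1$ represent the two square roots of $\gamma$. When $\Gamma$ has finite index in the norm one group of a quaternion order, both roots lie in the quaternion algebra and hence in $\Lambda$.

Every periodic orbit then enters Eq. (23), through a Hecke operator $T_\rho$. The assumption that only time-reversed pairs survive fails at precisely this step, in keeping with the known anomalies of arithmetic systems [22].

## VI. SUMMARY

On every closed oriented hyperbolic surface, the averaged quantum Liouville projectors approach the classical ones at resolutions corresponding to times up to $3\log(1/h)$. The first interference correction appears at $2\log(1/h)$ and is given by Eq. (23). On nonarithmetic surfaces it tends to the plateau (5), which for generic surfaces is the random matrix value.

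The results have three limitations. They require constant curvature, and they concern energy averages rather than individual pairs of eigenstates. The proof gives no rate in Eq. (4), so the plateau is established only when $t-2T_E$ tends to infinity sufficiently slowly. Finally, we have not determined whether the constant $3$ is optimal, or how $Q(\tau)$ behaves at large $\tau$ on arithmetic surfaces.

## APPENDIX A

Here we derive Eqs. (12)–(14). All expansions are taken to a fixed finite order, so they involve a number $k_0$ of derivatives of $g$ that does not depend on the observables.

Smoothing operators contribute $O(h^\infty)$ to $C_h$, uniformly in $t$. We may therefore assume that the kernels of $\hat A$ and $\hat B$ are supported close to the diagonal. They then lift to $\Gamma$-invariant operators on $\mathbb H$.

Put $f(\lambda)=\int g(t)e^{i\lambda t}dt$, define $f_1$ likewise from $g_1$, and let $\hat w(s)=\int w(E)e^{-iEs}dE$. Then

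$$\frac1{2\pi}\int w(hR)f_1(r-R)f(R-r')\,dR=\frac1{2\pi h}\iint\hat w\Big(\frac{t_1-t_2}h\Big)g_1(t_1)g(t_2)e^{irt_1-ir't_2}\,dt_1dt_2 .$$

If $g_1$ is replaced by one, the right side becomes $w(hr)f(r-r')$. The difference involves only $|t_1-t_2|\ge1$. By Eq. (6) and integration by parts, it is $O\big(h^\infty(1+r)^{-3}(1+r')^{-3}\big)$, which is summable over the spectrum. Hence

$$\int gC_h\,dt=\frac{h^2}V\int w(hR)\,\mathrm{Tr}\big[\hat A\,f(R-P)\,\hat B\,f_1(P-R)\big]\,dR+O(h^\infty). \tag{A1}$$

Next replace $f(R-P)$ and $f_1(P-R)$ by

$$\mathcal K=2\int g(t)e^{iRt}\cos\!\big(t\sqrt{-\Delta-\tfrac14}\big)dt,\qquad \mathcal K_1=2\int g_1(t)e^{-iRt}\cos\!\big(t\sqrt{-\Delta-\tfrac14}\big)dt .$$

Each replacement costs $O(h^{10})$ in trace norm. Indeed, $R\asymp1/h$, so the added terms $f(R+r_n)$ and $f_1(-R-r_n)$ are $O((R+r_n)^{-k_0})$. Each eigenvalue below $\frac14$ contributes $O(e^{t_0/2}R^{-k_0})$.

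On $\mathbb H$, the operator $\sin(t\sqrt{-\Delta-1/4})/\sqrt{-\Delta-1/4}$ has kernel $(2\pi)^{-1}(2\cosh t-2\cosh d)_+^{-1/2}$. The kernel of $\mathcal K$ on $\mathbb H$ is therefore

$$k(d)=-\frac1\pi\int_d^\infty\frac{\partial_t[g(t)e^{iRt}]}{\sqrt{2\cosh t-2\cosh d}}\,dt .$$

It vanishes for $d\ge t_0+1$. For $d\le t_0-4$, integration by parts makes it $O(R^{-10})$ in $C^2$.

In the remaining range put $t=d+s$. The radicand becomes

$$2\sinh d\,\big[\sinh s+\coth d\,(\cosh s-1)\big].$$

Apply the endpoint expansion of $\int_0^\infty s^{-1/2}e^{iRs}\psi(s)\,ds$, whose leading term is $\sqrt{\pi/R}\,e^{i\pi/4}\psi(0)$. This gives, in $C^2$ and uniformly in $t_0$,

$$k(d)=\sqrt{\frac R{2\pi\sinh d}}\;e^{iRd-i\pi/4}\Big[g(d)+\sum_{j\ge1}R^{-j}G_j(d)\Big]+O(R^{-10}). \tag{A2}$$

The sum is finite, and each $G_j$ is a linear combination of terms $\coth^k\!d\;g^{(m)}(d)$. The kernel of $\mathcal K_1$ is the complex conjugate expression with $g_1$ in place of $g$.

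We now use the standard expansion of a pseudodifferential operator on an oscillating function [15]. For a real phase $\Phi$ with $d\Phi\ne0$,

$$e^{-iR\Phi}\hat A(Ze^{iR\Phi})\sim\sum_jR^{-j}\mathcal L_jZ,\qquad\mathcal L_0=A(x,d\Phi).$$

The $\mathcal L_j$ are differential operators. Their coefficients are smooth in $(x,d\Phi)$ and polynomial in the higher derivatives of $\Phi$. The remainders are uniform over bounded families of phases and amplitudes.

Take $\Phi=d(\cdot,y)$. Its Hessian is $\coth d$ times the projection orthogonal to its gradient. All its higher derivatives are thus polynomials in $\coth d$ with coefficients smooth in $\xi_f$. Also, $\hat A$ maps $C^2$ remainders to bounded ones. Up to $O(R^{-10})$, the kernels of $\hat A\mathcal K$ and $\hat B\mathcal K_1$ on $\mathbb H$ are therefore

$$\mathcal G(x,y)=\sqrt{\frac R{2\pi\sinh d}}\,e^{iRd-i\pi/4}\alpha(x,y),\qquad \mathcal G_1(y,x)=\sqrt{\frac R{2\pi\sinh d}}\,e^{-iRd+i\pi/4}\beta(x,y),$$

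where $\alpha,\beta$ have the form (14) with $E=hR$. The kernels and their remainders vanish for $d\ge t_0+4$. The amplitudes have bounded derivatives because all derivatives of $d(x,y)$ of positive order are bounded for $d\ge1$.

Kernels on $M$ are sums over $\Gamma$ of kernels on $\mathbb H$. Unfolding one of the two sums writes the trace as

$$\sum_{\gamma\in\Gamma}\int_{\mathcal F}dx\int_{\mathbb H}dy\;\mathcal G(x,y)\,\mathcal G_1(\gamma y,x),$$

where $\mathcal F$ is a fundamental domain.

The point $y$ ranges over a set of area $O(e^{t_0})$, and for each $y$ only $O(e^{t_0})$ elements $\gamma$ contribute. The total volume is thus $O(h^{-6})$, and the remainders contribute $O(h^2)$ to Eq. (A1). Grouping the elements $\gamma$ into conjugacy classes and unfolding again gives Eqs. (12) and (13).

## APPENDIX B

Let $\Gamma,\Gamma'$ be cocompact lattices in $G$. Let $F,F'$ be continuous functions on $G$, left invariant under $\Gamma$ and $\Gamma'$ respectively. If $\Gamma\cap\Gamma'$ is a lattice, let $[F,F']$ be the mean of $FF'$ over $(\Gamma\cap\Gamma')\backslash G$. Otherwise let it be the product of the means of $F$ and $F'$. We prove that for every $\xi_0\in G$,

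$$\lim_{T\to\infty}\frac1{\ell_0}\int_0^{\ell_0}(FF')(\xi_0\mathsf a_s\mathsf k_\eta\mathsf a_T)\,ds=[F,F']. \tag{B1}$$

We first show that for every $\xi\in G$ and every probability density $\psi$,

$$\lim_{T\to\infty}\int(FF')(\xi\mathsf n_b\mathsf a_T)\,\psi(b)\,db=[F,F']. \tag{B2}$$

Suppose that $\Gamma\cap\Gamma'$ is a lattice. Since $\xi\mathsf n_b\mathsf a_T=\xi\mathsf a_T\mathsf n_{be^T}$, Eq. (B2) follows from the unique ergodicity of the horocycle flow on a compact quotient [23].

Otherwise, let $G$ act diagonally on $\mathcal X=(\Gamma\times\Gamma')\backslash(G\times G)$. By Ratner's theorem [12], the closure of the orbit of $(\xi,\xi)$ is a finite-volume orbit of a closed connected group containing the diagonal. The only such groups are the diagonal and $G\times G$. The first would make $\Gamma\cap\Gamma'$ a lattice, so the orbit is dense.

Shah's theorem [13] concerns a noncompact simple subgroup having a dense orbit in a finite-volume homogeneous space. It states that an absolutely continuous probability measure on an expanding horospherical orbit within that dense orbit converges, under powers of the expanding element, to the invariant probability measure of the whole space. Applied to $\mathcal X$, it gives Eq. (B2) for integer $T$. The right translates of $F$ and $F'$ by $\mathsf a_t$, $0\le t\le1$, form compact families, so Eq. (B2) holds for real $T$.

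To deduce Eq. (B1), put $b(s)=\eta\tanh(s/2)$ and $j(s)=2\log\cosh(s/2)$. Matrix multiplication gives

$$\xi_0\mathsf a_s\mathsf k_\eta\mathsf a_T=\xi_0\mathsf k_\eta\;\mathsf n_{b(s)}\,\mathsf a_T\,\mathsf a_{j(s)}\begin{pmatrix}1&b(s)e^{-T}\\0&1\end{pmatrix}.$$

By uniform continuity, the last factor may be dropped. Divide $[0,\ell_0]$ into short intervals and replace $j(s)$ by a constant on each. The error is small uniformly in $T$.

On each interval $s\mapsto b(s)$ is a diffeomorphism, so Eq. (B2) applies. The value $[F,F']$ is unchanged by a common right translation of $F$ and $F'$. This proves Eq. (B1).

## APPENDIX C

Equation (31) is a form of the Chebotarev theorem for closed geodesics. We derive it from Selberg's trace formula [16] in order to include glide reflections.

Let $\mathsf g(t)=\psi_1(|t|-X)$, where $\psi_1(t)=e^{-t/2}\psi(t)$. Let $k$ be the radial kernel with spectral multiplier $\int\mathsf g(t)e^{irt}dt$. It is $O(e^{-X/2})$ and is supported in $d\le X+O(1)$.

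Since $N$ is normal in $\Lambda$, the element $\rho_0$ acts as an isometry of $N\backslash\mathbb H$. We compute in two ways the trace of this isometry composed with the operator defined by $k$.

On the spectral side, the constant function contributes $e^{X/2}\int\psi\,dt+o(1)$. All other eigenfunctions together contribute $o(e^{X/2})$, because the surface has a spectral gap.

The geometric side is a sum over the $N$-classes in $N\rho_0$. For a translation or glide reflection,

$$\cosh d(z,\rho z)=\cosh l+(\cosh l-\delta)\sinh^2u .$$

Regard $k$ as a function of $\cosh d$, so that $\mathsf g(l)=\int k(\cosh l+q^2/2)\,dq$. The orbital integral is then

$$\ell_N\int k\,\cosh u\,du=\frac{\ell_N\,\mathsf g(l)}{\sqrt{2(\cosh l-\delta)}}.$$

There are finitely many classes with $l=0$. Reflections contribute zero, by the same formula. The identity contributes $O(e^{-X/2})$. A rotation contributes $O(1)$, since its integrand is supported in a disc of area $O(e^{X/2})$.

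Equating the two sides and dividing by $e^{X/2}$ gives Eq. (31).

Finally, suppose that the classes of $\Gamma$ are weighted by a nontrivial unitary character. The corresponding twisted Laplacian has no zero eigenvalue, so the same calculation gives the limit zero.
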